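\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\rU}{\mathrm{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

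\begin{document}

\title[2D NSEs with no-slip walls and white noise]
{Global solutions, invariant measures and large deviations for the 2D Navier-Stokes equations with no-slip walls and space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the two-dimensional Navier-Stokes equations in a bounded Lipschitz domain, with no-slip boundary conditions and space-time white noise of any intensity. They mix exponentially fast and their invariant measure has Gaussian tails. As the noise vanishes, the invariant measures satisfy a large deviation principle, for the zero force and for every force with at most countably many Freidlin-Wentzell classes. The noise may also be slightly rougher than white.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about a two-dimensional incompressible fluid that fills a bounded Lipschitz domain $D$, sticks to its boundary, and is stirred by a very irregular random force. In functional form the equations are
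\begin{equation}\label{SNS}
du+\big(Au+B(u,u)\big)\,dt=h\,dt+\sqrt\eps\,A^{-\frac\alpha2}\,dW,\qquad u(0)=x.
\end{equation}
Here $A$ is the Stokes operator with Dirichlet boundary conditions in the space $H$ of square integrable divergence free fields, $B$ is the convection term, $h$ is a deterministic force and $W$ is a cylindrical Wiener process on $H$. The noise has trace class covariance when $\alpha>1$. Our main interest is in $\alpha=0$, which is space-time white noise.

Brze\'zniak and Cerrai \cite{BC} proved that the invariant measures $\nu_\eps$ of \eqref{SNS} satisfy a large deviation principle (LDP), governed by the quasi-potential, under three restrictions: the domain is a torus, $\alpha>1$, and $h=0$. They asked whether their exponential estimates survive without the trace class condition, and they left the Dirichlet problem for later. Their paper continued a study with Freidlin \cite{BCF} that was aimed at white noise. There the noise had to be regularized, and the regularization was removed in the quasi-potential but not in the equation. With walls, equation \eqref{SNS} is known to be well posed for $\alpha>0$, see \cite{BL}. For $\alpha=0$ the energy is infinite and, to our knowledge, no solution has been constructed.

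We treat every $\alpha\ge-1/100$ and prove the following. For all $\eps>0$ and all $h$, the solutions driven by a regularized noise converge, with no counterterm, to a global solution of \eqref{SNS} (Theorem \ref{thm-global}). The resulting Markov process has invariant measures, and they have Gaussian tails. For white noise the invariant measure is unique and exponentially mixing (Theorem \ref{thm-invariant}). Finally, $\{\nu_\eps\}$ satisfies an LDP if $h=0$ or, more generally, if the deterministic dynamics has at most countably many equivalence classes (Theorem \ref{thm-main}). For the remaining forces we obtain the LDP only along subsequences. The number $1/100$ has not been optimized.

For white noise the closest results are on the torus. Da Prato and Debussche \cite{DPD} obtained global solutions from an explicit Gaussian invariant measure. That measure owes its invariance to the identity $\lb Au,B(u,u)\rb=0$, which fails at a no-slip wall. Hairer and Rosati \cite{HR} replaced it by a paracontrolled energy estimate, with doubly exponential growth in time. Hairer and Zhao \cite{HZ} proved bounds uniform in time, mixing, and stretched exponential tails, when the noise is weak enough at high frequencies. Both papers work with Fourier analysis, which commutes with $A$ only in the absence of a boundary.

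As for the LDP, Cerrai and Paskal \cite{CP} let the correlation length of the noise vanish together with $\eps$, on the torus and with $h=0$. Bai, Feng and Zhao \cite{BFZ} recently improved this, as part of a general theory for equations with one globally attracting equilibrium. Martirosyan \cite{Ma2} considered walls, a general force and smooth noise. He proved exponential concentration near the $\omega$-limit points, and the full LDP when the limiting dynamics is trivial. Thus Theorem \ref{thm-main} appears to be new for smooth noise as well, as soon as there is more than one class.

Let us explain where the difficulty lies. If one subtracts from $u$ the solution $z$ of the linear equation, the energy balance of the remainder $w$ contains the term $B(w,z)$. It describes the sweeping of the noise by the large scales, and its natural estimate exceeds the dissipation by a logarithm. We subtract instead a Gaussian field that is itself transported by the large scales, frozen over short time intervals. This requires estimates that do not deteriorate as the transporting velocity grows. They come from the energy identity for the transport equation, the energy identity for its adjoint, and the Lieb-Thirring inequality, see Lemma \ref{lem-transport}. None of the three sees the drift or the boundary, and together they gain a power where only a logarithm was missing.

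Stochastic objects that depend on the solution were used by Bringmann and Cao \cite{BrC} for the Abelian Higgs model, and it is noted in \cite{HZ} that it was unclear how to use them for Navier-Stokes. From \cite{HR,HZ} we take the splitting of the noise at a frequency that depends on the size of the solution, and from \cite{HZ} the Lyapunov function $\Theta$. The passage from controlled equations to exponential estimates follows \cite{BD,BFZ}.

Section \ref{sec-prel} contains the notation and the local theory, and Section \ref{sec-skeleton} deals with the skeleton equation and the quasi-potential. The main theorems are stated in Section \ref{sec-main}. The a priori estimate, on which all of them rest, is proved in Section \ref{sec-apriori}. In Section \ref{sec-exp} we derive from it the exponential estimates and mixing. Sections \ref{sec-lower}, \ref{sec-upper} and \ref{sec-balance} give the proof of the LDP. Two appendices construct the square of the stochastic convolution and study its mean near the wall.

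\section{Notation and preliminaries}\label{sec-prel}

Let $D\subset\R^2$ be a bounded Lipschitz domain. The spaces $H$ and $V$ are the closures, in $L^2$ and in $H^1$, of the smooth divergence free fields with compact support in $D$. The Stokes operator $A$ is associated with the form $\int_D|\nabla u|^2$ on $V$, and its eigenvalues are $0<\lambda_1\le\lambda_2\le\dots$. We write $H_s=D(A^{s/2})$, $|u|_s=|A^{s/2}u|_H$ and $|u|=|u|_0$, so that $V=H_1$ and $V'=H_{-1}$. The spectral projections of $A$ on $[0,N^2]$ and on $[4^j\lambda_1,4^{j+1}\lambda_1)$ are denoted by $\Pi_N$ and $\pi_j$. Throughout,
\[
h\in V',\qquad \gamma=\tfrac1{100},\qquad \alpha\ge-\gamma,\qquad Q=A^{-\alpha/2}.
\]
Unless stated otherwise, constants $c$ may depend on $D$, $\alpha$, $h$, the time horizon, and an upper bound $\eps_0$ for $\eps$.

We place $D$ inside a large torus $\T$ and extend all fields by zero. Then
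\begin{equation}\label{extension}
H_s\hookrightarrow H^s(\T),\qquad 0\le s\le \tfrac{11}8.
\end{equation}
For $s\le1$ this follows by interpolation. For $1<s<3/2$ one has $H_s\hookrightarrow H^s(D)$, which is classical for smooth domains and is proved in \cite{GT} for Lipschitz ones. It remains to apply to $\nabla u$ the fact that extension by zero is bounded on $H^{s-1}(D)$. In particular $|u|_{L^4}\le c|u|_{1/2}\le c|u|^{1/2}|u|_1^{1/2}$.

For a matrix field $F\in H^{-s}(\T)$, $0\le s\le3/8$, we define $\dv F\in H_{-1-s}$ by $\lb\dv F,\phi\rb=-\sum_{i,j}\lb F_{ij},\partial_i\phi_j\rb$. We put $B(u,v)=\dv(u\otimes v)$. Then
\begin{equation}\label{B}
|B(u,v)|_{-1}\le|u|_{L^4}|v|_{L^4},\qquad \lb B(u,v),v\rb=0\quad\text{for }u\in H\cap L^4,\ v\in V.
\end{equation}
Let $\cC$ be the closure of the smooth fields in the Besov space $B^{-2/9}_{\infty,\infty}(\T)$. Since $2/9<1/4$, the product estimates of \cite[Theorems 2.82 and 2.85]{BCD} give
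\begin{equation}\label{product}
|v\otimes z|_{H^{-1/4}}\le c\,|v|_{1/4}\,|z|_{\cC}.
\end{equation}
We set $\cB(z)v=\dv(v\otimes z+z\otimes v)$.

We use the Lieb-Thirring inequality \cite{LT} in the following form, see \cite{GMT}. If $C=\sum_i c_i\lb\cdot,\phi_i\rb\phi_i$ with $c_i\ge0$ and $\{\phi_i\}$ orthonormal in $H$, then
$\int_D(\sum_ic_i|\phi_i|^2)^2\le c\|C\|\Tr(AC)$. Hence a centered Gaussian field $\zeta$ with covariance $C$ satisfies
\begin{equation}\label{LT}
\E|\zeta|_{L^4}^4\le c\,\|C\|\,\Tr(AC).
\end{equation}
Taking $C=\Pi_N$ one also finds that $\Pi_N$ has rank at most $cN^2$. We shall use freely that all moments of the norm of a Gaussian vector are comparable.

Let $E=L^4\cap H_{1/4}$, with the sum of the two norms, and
\[
\cY_T=L^4(0,T;E),\quad \cZ_T=L^{20}(0,T;\cC),\quad \cW_T=C([0,T];H)\cap L^2(0,T;V),
\]
with $|w|^2_{\cW_T}=\sup_t|w|^2+\int_0^T|w|_1^2$. By interpolation, $\cW_T$ embeds in $\cY_T$ and in $L^{8/3}(0,T;H_{3/4})$. Our state space $\cX$ is the completion of $H$ in the norm
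\[
|x|_\cX=\Big(\int_0^\infty|e^{-tA}x|_E^4\,dt\Big)^{1/4}.
\]
It is separable, $H\hookrightarrow\cX\hookrightarrow V'$, and $e^{-tA}$ is a strongly continuous semigroup on it.

The operator $\cK f(t)=\int_0^te^{-(t-s)A}f(s)\,ds$ is bounded as a map
\begin{equation}\label{duhamel}
L^2(0,T;V')\to\cW_T,\qquad L^{10/3}(0,T;H_{-11/8})\to C([0,T];H)\cap\cY_T.
\end{equation}
The first assertion is the energy estimate. The second is Young's inequality: the norms of $e^{-tA}$ from $H_{-11/8}$ to $H$ and to $H_{1/2}$ are at most $t^{-11/16}\in L^{10/7}(0,T)$ and $t^{-15/16}\in L^{20/19}(0,T)$. Note that $\frac14+\frac1{20}=\frac3{10}$, so \eqref{duhamel} applies to $\cB(z)v$ for $v\in\cY_T$ and $z\in\cZ_T$.

\begin{lemma}\label{lem-pert}
Given $T,K>0$, there are $\eta,C>0$ with the following property. Let $t\le T$, $|v|_{\cY_t}+|z|_{\cZ_t}\le K$, and let $\chi:[0,t]\to[0,1]$ be measurable. For $a\in\cY_t$ the equation
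\begin{equation}\label{pert}
\xi=a-\cK\big[B(v,\xi)+B(\xi,v)+\cB(z)\xi+\chi B(\xi,\xi)\big]
\end{equation}
has at most one solution in $\cY_t$. If $|a|_{\cY_t}\le\eta$ it has one, and $|\xi|_{\cY_t}\le C|a|_{\cY_t}$.
\end{lemma}

\begin{proof}
Put $L\xi=\cK[B(v_1,\xi)+B(\xi,v_2)+\cB(z)\xi]$. By \eqref{B}, \eqref{product} and \eqref{duhamel}, for every interval $J$,
\[
|L(1_J\xi)|_{\cY_t}\le c\big(|1_Jv_1|_{\cY_t}+|1_Jv_2|_{\cY_t}+|1_Jz|_{\cZ_t}\big)|1_J\xi|_{\cY_t}.
\]
Divide $[0,t]$ into intervals on which the factor in front of $|1_J\xi|_{\cY_t}$ is at most $1/2$. Their number is controlled by the norms of $v_1,v_2,z$. Solving on one interval after another, we see that $1+L$ is invertible on $\cY_t$, with a bound that depends only on these norms and on $T$. With $v_1=v_2=v$, existence follows from the contraction principle in a small ball. With $v_1=v+\chi\xi$ and $v_2=v+\chi\xi'$ we see that two solutions $\xi,\xi'$ coincide.
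\end{proof}

\begin{proposition}\label{prop-local}
For $a\in\cY_T$ and $z\in\cZ_T$ consider the equation
\begin{equation}\label{eq-v}
v=a-\cK\big[B(v,v)+\cB(z)v\big].
\end{equation}
\begin{enumerate}
\item There is a unique maximal solution. Either it belongs to $\cY_T$, or it is defined on some $[0,T_*)$ with $0<T_*\le T$ and $|v|_{\cY_t}\to\infty$ as $t\uparrow T_*$.
\item For every $K$ there are $\eta,C>0$ such that, if $|v|_{\cY_T}+|z|_{\cZ_T}\le K$ and $r:=|a'-a|_{\cY_T}+|z'-z|_{\cZ_T}\le\eta$, then the solution $v'$ with data $(a',z')$ exists on $[0,T]$ and
\[
|v'-v|_{\cY_T}+|(v'-a')-(v-a)|_{C([0,T];H)}\le Cr.
\]
\item If $z=0$, then $|v|_{\cY_T}$ is bounded in terms of $T$ and $|a|_{\cY_T}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $v\in\cY_t$ be a solution on $[0,t]$, $0\le t<T$, extended by zero. Then $v+\xi$ solves \eqref{eq-v} on a longer interval exactly when $\xi$ solves \eqref{pert} with $\chi=1$ and with a datum that vanishes on $[0,t]$. This datum is small if the interval is only slightly longer, so $v$ can be continued. Uniqueness is part of Lemma \ref{lem-pert}.

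(2) Apply the lemma to $\xi=v'-v$, with $z'$ in place of $z$ and with datum $a'-a-\cK\cB(z'-z)v$. Then use \eqref{duhamel}.

(3) By \eqref{B}, $w=v-a$ satisfies $\frac d{dt}|w|^2+|w|_1^2\le c|a|_{L^4}^4(1+|w|^2)$.
\end{proof}

\section{The skeleton equation}\label{sec-skeleton}

For $x\in\cX$ and a control $\vp\in L^2(0,T;H)$, let $u_0^{x,\vp}\in C([0,T];\cX)$ be the solution of
\[
u'+Au+B(u,u)=h+Q\vp,\qquad u(0)=x.
\]
It is given by Proposition \ref{prop-local} with $z=0$ and $a=e^{-tA}x+\cK(h+Q\vp)$. We call $\frac12\int|\vp|^2dt$ the \emph{action} of $\vp$. For positive times, and from time $0$ if $x\in H$,
\begin{equation}\label{energy}
\frac d{dt}|u|^2+|u|_1^2\le|h+Q\vp|_{-1}^2.
\end{equation}

\begin{lemma}\label{lem-skel}
Let $R,s\ge0$.
\begin{enumerate}
\item If $x_k\to x$ in $\cX$ and $\vp_k\to\vp$ weakly, then $u_0^{x_k,\vp_k}\to u_0^{x,\vp}$ in $C([0,T];\cX)$ and in $C([t,T];H)$ for every $t>0$.
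\item The set $K(R,s)$ of all $u_0^{x,\vp}(1)$, with $|x|_\cX\le R$ and action at most $s$, is relatively compact in $H$.
\item There is $C=C(R,s)$, independent of $T$, such that for $|x|\le R$, $x'\in H$ and $\vp$ of action at most $s$, some control $\vp'$ satisfies
\[
|\vp'-\vp|_{L^2(0,T;H)}\le C|x-x'|,\qquad |u_0^{x',\vp'}(t)-u_0^{x,\vp}(t)|\le Ce^{-t}|x-x'|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\vp\mapsto\cK Q\vp$ is compact into $\cW_T$, being the norm limit of the compact maps $\vp\mapsto\cK\Pi_NQ\vp$. Now use Proposition \ref{prop-local}(2).

(2) A sequence $u_k$ of such solutions is bounded in $\cY_1$. So $u_k(t_k)$ is bounded in $H_{1/4}$ for some $t_k\le1/2$. Along a subsequence $t_k$ converges, $u_k(t_k)$ converges in $H$ and the shifted controls converge weakly. By (1), $u_k(1)$ converges in $H$.

(3) We use the Foias-Prodi argument. Let $u=u_0^{x,\vp}$, and let $u+d$ be the solution from $x'$ with the feedback control $\vp'=\vp-N^2Q^{-1}\Pi_Nd$. Since $|\lb B(d,u),d\rb|\le c|d|\,|d|_1|u|_1$,
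\[
\frac d{dt}|d|^2+N^2|d|^2\le c\,|u|_1^2|d|^2.
\]
By \eqref{energy}, $\int_0^t|u|_1^2\le R^2+cs+2t|h|^2_{-1}$. It suffices to take $N$ large, depending on $h$.
\end{proof}

For $x,y\in H$ we define the quasi-potential
\[
\rU(x,y)=\lim_{r\downarrow0}\ \inf\Big\{\frac12\int_0^T|\vp|^2dt:\ T>0,\ |u_0^{x,\vp}(T)-y|<r\Big\},
\]
and we put $\rU(x,y)=\infty$ for $y\in\cX\setminus H$. When $h=0$, $\rU(0,\cdot)$ is the lower semicontinuous envelope of the quasi-potential as defined in \cite{BC,BCF}.

A \emph{minimal set} is a minimal element among the non-empty compact subsets of $H$ that are forward invariant for the uncontrolled equation. Let $\cM$ be the closure in $H$ of the union of all minimal sets. By Zorn's lemma, every non-empty compact forward invariant set meets $\cM$. By \eqref{energy} and Lemma \ref{lem-skel}(2), $\cM$ is non-empty and compact, and $\cM=\{0\}$ if $h=0$.

\begin{lemma}\label{lem-U}
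The function $\rU$ is lower semicontinuous on $H\times H$ and satisfies the triangle inequality. Moreover $\rU(x,y)\le c|x-y|^2$ for $x,y\in\cM$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-skel}(3), the starting point of a path of bounded action can be moved a little, at the price of a small change of its action and of its endpoint, uniformly in its duration. This gives the first two claims. If $y$ lies in a minimal set, its uncontrolled orbit comes back arbitrarily close to $y$ at arbitrarily large times. Following that orbit from $x$ as in Lemma \ref{lem-skel}(3) gives $\rU(x,y)\le c|x-y|^2$. The bound extends to $y\in\cM$ by lower semicontinuity.
\end{proof}

As in \cite[Chapter 6]{FW}, two points $x,y\in\cM$ are called equivalent if $\rU(x,y)=\rU(y,x)=0$. Two points of $\cM$ in the $\omega$-limit set of one orbit are equivalent. So there are at most countably many classes whenever $\cM$ is covered by countably many steady states, periodic orbits and other transitive sets, chaotic or not.

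\section{LDP for stochastic NSEs in a bounded domain}\label{sec-main}

We take $W$ two-sided and regularize the noise by replacing $Q$ with
\[
Q_\delta=g_\delta(A)Q,\qquad g_\delta(\lambda)=\Big(1-\Big(\frac{\delta\lambda}{1+\delta\lambda}\Big)^{1+\alpha}\Big)^{1/2},\qquad0<\delta<1.
\]
For white noise this is $Q_\delta=(I+\delta A)^{-1/2}$. Put
\[
z(t)=\int_{-\infty}^te^{-(t-s)A}Q\,dW(s),\qquad z_\delta=g_\delta(A)z.
\]
Since $\E|z_\delta(t)|^2_{1/2}<\infty$, Proposition \ref{prop-local}(3) shows that \eqref{SNS} with $Q_\delta$ in place of $Q$ has a unique global mild solution $u^x_{\eps,\delta}$ with paths in $\cY_T$. The next result is proved in the appendices.

\begin{proposition}\label{prop-noise}
Let $T,p<\infty$. As $\delta\to0$, $z_\delta\to z$ in $L^p(\Omega;C([0,T];\cX)\cap\cZ_T)$. There are constants $c_\delta$ such that $z_\delta\otimes z_\delta-c_\delta1_D\,\mathrm{Id}$ converges in $L^4(\Omega\times[0,T];H^{-1/4}(\T))$ to a stationary process $\fz$. Moreover, for $\Lambda\ge1$,
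\begin{equation}\label{high}
\E\big(|(I-\Pi_\Lambda)z(t)|_\cX+|(I-\Pi_\Lambda)z(t)|_\cC\big)^p\le c_p\Lambda^{-p/5}.
\end{equation}
\end{proposition}

Note that $\dv(1_D\,\mathrm{Id})=0$, so the constants $c_\delta$ do not enter the equation.

\begin{definition}\label{def-sol}
Let $x\in\cX$ and let $f$ be progressively measurable with paths in $L^2(0,T;V')$. A solution of \eqref{SNS} with additional force $f$ is a process $u=\sqrt\eps\,z+v$, where $v\in\cY_T$ and
\begin{equation}\label{sol}
v=e^{-tA}\big(x-\sqrt\eps\,z(0)\big)+\cK\big[h+f-B(v,v)-\sqrt\eps\,\cB(z)v-\eps\dv\fz\big].
\end{equation}
We denote it by $u_\eps^x$ if $f=0$ and by $u_\eps^{x,\vp}$ if $f=Q\vp$.
\end{definition}

By Proposition \ref{prop-local} there is a unique maximal solution. It is adapted and continuous in $\cX$. For $\alpha>0$ one has $\fz=z\otimes z$, and this is the usual notion of solution.

\begin{theorem}\label{thm-global}
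For every $\eps>0$ and $x\in\cX$ the solution $u_\eps^x$ is almost surely global, and $u^x_{\eps,\delta}\to u_\eps^x$ in probability in $C([0,T];\cX)$ as $\delta\to0$, for every $T$. The solutions form a Feller Markov family on $\cX$.
\end{theorem}

We denote the transition probabilities by $P^\eps_t(x,\cdot)$, and set
\[
\Theta(x)=\inf\{|x_1|:\ x_1\in H,\ |x-x_1|_\cX<1\}.
\]
This function is finite and upper semicontinuous on $\cX$, and $|x|_\cX\le1+c\,\Theta(x)$.

\begin{theorem}\label{thm-invariant}
For every $\eps>0$ equation \eqref{SNS} has an invariant measure.
\begin{enumerate}
\item There is $\kappa=\kappa(D,\alpha)>0$ and, for every $\eps_0$, there is $r_0$, such that every invariant measure $\nu_\eps$ satisfies
\begin{equation}\label{tails}
\nu_\eps\big(\Theta>r\big)\le e^{-\kappa r^2/\eps},\qquad r\ge r_0,\quad\eps\le\eps_0.
\end{equation}
\item If $\alpha\le1/4$, in particular for white noise, $\nu_\eps$ is unique and there are $C_\eps,\omega_\eps>0$ such that
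$\|P_t^\eps(x,\cdot)-\nu_\eps\|_{TV}\le C_\eps(1+\Theta(x))e^{-\omega_\eps t}$.
\end{enumerate}
\end{theorem}

To describe the rate function, we call $J:\cM\to[0,\infty)$ \emph{balanced} if $\min J=0$, if $J(y)\le J(x)+\rU(x,y)$ on $\cM$, and if
\begin{equation}\label{balance}
\min_{x\in\cM_-,\,y\in\cM_+}\big(J(x)+\rU(x,y)\big)=\min_{x\in\cM_+,\,y\in\cM_-}\big(J(x)+\rU(x,y)\big)
\end{equation}
for every partition of $\cM$ into two non-empty closed sets $\cM_\pm$. By Lemma \ref{lem-U}, a balanced function is continuous and constant on each class. In what follows an LDP always has speed $\eps$ and a rate function with compact level sets.

\begin{theorem}\label{thm-main}
For each $\eps>0$ let $\nu_\eps$ be an invariant measure of \eqref{SNS}.
\begin{enumerate}
\item Every sequence $\eps_k\to0$ has a subsequence along which $\nu_\eps$ satisfies an LDP in $\cX$ with rate function
\begin{equation}\label{rate}
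I(y)=\min_{x\in\cM}\big(J(x)+\rU(x,y)\big),
\end{equation}
for some balanced $J$.
\item If $\cM$ has at most countably many classes, there is exactly one balanced function, and the whole family $\{\nu_\eps\}$ satisfies the LDP. In particular, for $h=0$ it satisfies the LDP with rate function $\rU(0,\cdot)$.
\end{enumerate}
If $\alpha>0$, the same statements hold in $H$.
\end{theorem}

For finitely many classes, results of the type (2) go back to \cite[Chapter 6]{FW} for diffusions and to \cite{Ma1} for the damped wave equation.

\section{A priori estimates}\label{sec-apriori}

\begin{theorem}\label{thm-apriori}
There are $K_0,T_0\ge2$, depending only on $D$, such that the following holds for all $T\ge T_0$ and $\eps_0>0$. The probability that the solution in Definition \ref{def-sol} exists on $[0,T]$ and satisfies
\[
|v|_{\cY_T}\le M^2,\qquad\Theta(u(T))\le M/2,
\]
tends to $1$ as $M\to\infty$. The convergence is uniform over $\eps\le\eps_0$, over $\Theta(x)\le M$, and over progressively measurable $f$ with $|f|_{L^2(0,T;V')}\le M/K_0$ almost surely.
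\end{theorem}

The main ingredient is the following lemma, whose constants do not depend on the drift.

\begin{lemma}\label{lem-transport}
Let $b\in V$, $\Lambda\ge1$ and $\eps\le\eps_0$, and let $\zeta$ solve
\begin{equation}\label{transport}
d\zeta+\big(A\zeta+B(b,\zeta)\big)\,dt=\sqrt\eps\,\Pi_\Lambda Q\,dW,\qquad\zeta(0)=0.
\end{equation}
Then, with $c$ independent of $b$, $\Lambda$ and $t>0$,
\[
\E|\zeta(t)|_{L^4}\le c\Lambda^\gamma,\qquad\E|\zeta(t)|_{1/4}\le c\Lambda^{\gamma+1/4},\qquad\E|\zeta(t)|_{-1}^2\le c\Lambda^{2\gamma}\,t\log(2+1/t).
\]
\end{lemma}

\begin{proof}
Let $R(t)$ be the semigroup generated by $-A-B(b,\cdot)$. Its adjoint is obtained by changing $b$ to $-b$. By \eqref{B} both are contractions in $H$, and
\[
2\int_0^\infty|R(s)\phi|_1^2\,ds\le|\phi|^2,\qquad2\int_0^\infty|R(s)^*\phi|_1^2\,ds\le|\phi|^2.
\]
Write $\zeta=\sum_j\zeta_j$, where $\zeta_j$ is driven by $G_j\,dW$, with $G_j=\sqrt\eps\,\pi_j\Pi_\Lambda Q$. The covariance of $\zeta_j(t)$ is $C_j=\int_0^tR(s)G_j^2R(s)^*ds$. Since $|G_j\phi|^2\le c\,4^{j(\gamma-1)}|\phi|_1^2$, the second inequality gives
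\[
\lb C_j\phi,\phi\rb=\int_0^t|G_jR(s)^*\phi|^2ds\le c\,4^{j(\gamma-1)}|\phi|^2.
\]
The first one gives, for an orthonormal basis $\{e_i\}$ of $H$,
\[
\Tr(AC_j)=\sum_i\int_0^t|R(s)G_je_i|_1^2\,ds\le\Tr G_j^2\le c\,4^{j(\gamma+1)}.
\]
By \eqref{LT}, $\E|\zeta_j(t)|_{L^4}\le c\,2^{j\gamma}$. The same bound then holds in $H$, and interpolation with $\E|\zeta_j(t)|_1^2=\Tr(AC_j)$ yields $\E|\zeta_j(t)|_{1/4}\le c\,2^{j(\gamma+1/4)}$. Summing over $2^j\le c\Lambda$ proves the first two estimates.

The covariance of $\zeta(t)$ has norm at most $c\,t\Lambda^{2\gamma}$, because $R$ is a contraction. Therefore
\[
\E|\zeta(t)|_{-1}^2\le c\,t\Lambda^{2\gamma}\sum_{\lambda_i\le1/t}\lambda_i^{-1}+t\,\E|\zeta(t)|^2,
\]
and the third estimate follows from $\lambda_i\ge i/c$.
\end{proof}

With $b=0$ and $t\to\infty$ we see that the first two estimates also hold for $\Pi_\Lambda z(t)$.

\begin{proof}[Proof of Theorem \ref{thm-apriori}]
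We fix
\[
\Lambda=M^4,\qquad N=M^{1/4},\qquad\tau=M^{-7/4},
\]
and $x_1\in H$ with $|x_1|\le2M$ and $|x-x_1|_\cX<1$. Let $v$ be the maximal solution of \eqref{sol} and $T_*\le T$ its lifetime.

\emph{Step 1: the highest frequencies.} Put $z^<=\Pi_\Lambda z$, $z^>=z-z^<$ and $y=v+\sqrt\eps\,z^<$. Then
\[
B(v,v)+\sqrt\eps\,\cB(z)v+\eps\dv\fz=B(y,y)+\dv S,
\]
where
\[
S=\sqrt\eps\,(v\otimes z^>+z^>\otimes v)+\eps\,(\fz-z^<\otimes z^<).
\]
Let $S^\flat$ be the part of the Fourier series of $S$ on $\T$ with frequencies at most $M^2$, and let $S^\sharp=S-S^\flat$. Thus
\begin{equation}\label{split}
|S^\flat|_{L^2}\le cM^{1/2}|S|_{H^{-1/4}},\qquad|S^\sharp|_{H^{-3/8}}\le cM^{-1/4}|S|_{H^{-1/4}}.
\end{equation}
We define
\[
\rho=e^{-tA}\big(x-x_1-\sqrt\eps\,z^>(0)\big)-\cK\dv S^\sharp.
\]
Then $y-\rho$ starts from $x_1$, belongs to $\cW_t$ for $t<T_*$, and satisfies
\[
d(y-\rho)+\big(A(y-\rho)+B(y,y)\big)dt=(h+f-\dv S^\flat)\,dt+\sqrt\eps\,\Pi_\Lambda Q\,dW.
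\]

\emph{Step 2: the transported field.} For $k\ge-1$ let $t_k=\max(k\tau,0)$ and $I_k=[t_k,(k+2)\tau)$. Let $\chi_k(t)=(1-|t/\tau-k-1|)_+$. On $[0,\infty)$ the function $\chi_k$ vanishes outside $I_k$, $\sum_k\chi_k=1$ and $|\chi_k'|\le1/\tau$. We let $\zeta^k$ solve the equation in \eqref{transport} on $I_k$, with $\zeta^k(t_k)=0$ and drift $b_k$, where
\[
b_k=\Pi_Nw(t_k),\qquad w=y-\rho-\zeta,\qquad\zeta=\sum_k\chi_k\zeta^k.
\]
This is a legitimate recursion, since $w(0)=x_1$ and $w(t_k)$ involves only $\zeta^{k-1}$ for $k\ge1$. If $t_k\ge T_*$ we take $b_k=0$. The noise cancels in the equation for $w$:
\begin{equation}\label{eq-w}
w'+Aw+B(y,y)=h+f-\dv S^\flat+\sum_k\chi_kB(b_k,\zeta^k)-\sum_k\chi_k'\zeta^k.
\end{equation}
Since $y=w+\rho+\zeta$, this can be written as
\begin{equation}\label{eq-w2}
w'+Aw+B(y,w)+B(w,\rho)=f+G,
\end{equation}
where
\[
G=h-\dv S^\flat-B(\rho+\zeta,\rho+\zeta)-\sum_k\chi_kB(w-b_k,\zeta^k)-\sum_k\chi_k'\zeta^k.
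\]

\emph{Step 3: the good event.} Put
\[
m(t)=\sum_k1_{I_k}(t)\big(|\zeta^k(t)|_{L^4}+\tau^{-1/2}|\zeta^k(t)|_{-1}\big).
\]
At each time at most two terms are present. The drift $b_k$ is known at time $t_k$, so Lemma \ref{lem-transport} applies to $\zeta^k$ conditionally on the past. It gives $\E\,m(t)^8\le c(M^{0.04}\log M)^8$ and $\E|\zeta(t)|_E^4\le c(M^{1.04})^4$. By Proposition \ref{prop-noise} and Chebyshev's inequality, the probability that
\begin{align*}
|m|_{L^8(0,T)}+m(T)+|z^<|_{L^8(0,T;L^4)}+|\fz|_{L^4(0,T;H^{-1/4})}&\le M^{1/20},\\
|\zeta|_{\cY_T}+|z^<|_{\cY_T}&\le M^{1.04}\log M,\\
|z^>|_{\cZ_T}+|z^>(0)|_\cX+|z^>(T)|_\cX&\le M^{-0.8}\log M
\end{align*}
tends to $1$, with the required uniformity. From now on we work on this event and take $M$ large.

\emph{Step 4: the error terms.} Testing \eqref{eq-w2} with $w$ and using \eqref{B} we get
\begin{equation}\label{en-w}
\frac d{dt}|w|^2+|w|_1^2\le c_0|\rho|_{L^4}^4|w|^2+2|f+G|_{-1}^2,
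\end{equation}
where $c_0$ depends only on $D$. Let $C_0=e^{81c_0}$, and choose $K_0,T_0\ge2$ with
$C_0(4e^{-\lambda_1T_0}+8K_0^{-2})\le1/16$. Suppose that for some $t<T_*$
\begin{equation}\label{boot}
|w|_{\cW_t}^2\le16\,C_0M^2,\qquad|\rho|_{\cY_t}\le3.
\end{equation}
In this step all norms in time are taken over $(0,t)$. We have
\begin{equation}\label{v-bound}
|v|_{\cY_t}=|w+\rho+\zeta-\sqrt\eps\,z^<|_{\cY_t}\le cM^{1.04}\log M.
\end{equation}
By \eqref{product}, the norm of $S$ in $L^{10/3}(H^{-1/4})$ is at most $cM^{0.24}\log^2M$. Hence \eqref{split} and \eqref{duhamel} give
\begin{equation}\label{rho}
|\rho|_{\cY_t}\le2,\qquad|\cK\dv S^\sharp|_{C([0,t];H)}\le1,\qquad|\dv S^\flat|_{L^2(V')}\le M^{3/4}.
\end{equation}

Next, $|y|_{L^4(L^4)}\le cM$ and $|b_k|_{L^4}\le cN^{1/2}M$ for $t_k\le t$. So \eqref{eq-w} yields the crude bound $|w'|_{L^2(V')}\le cM^2$. For $s\in I_k$, $s\le t$, we split $w(s)-b_k$ into $(I-\Pi_N)w(s)$ and $\Pi_N(w(s)-w(t_k))$, and find
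\[
|w(s)-b_k|_{L^4}\le\ell(s):=cN^{-1/4}|w(s)|_{3/4}+cN^{3/2}\int_{(s-2\tau)_+}^s|w'(r)|_{-1}\,dr.
\]
By Young's inequality for convolutions,
\[
|\ell|_{L^{8/3}}\le cN^{-1/4}M+cN^{3/2}\tau^{7/8}M^2=cM^{15/16}+cM^{27/32}.
\]
Therefore
\begin{align*}
|G|_{L^2(V')}&\le c\big(1+M^{3/4}+(|\rho|_{\cY_t}+|m|_{L^4})^2+|\ell|_{L^{8/3}}|m|_{L^8}+\tau^{-1/2}|m|_{L^2}\big)\\
&\le cM^{79/80}\le M/K_0.
\end{align*}

\emph{Step 5: conclusion.} Gronwall's lemma applied to \eqref{en-w} now gives
\[
|w|_{\cW_t}^2\le12\,C_0M^2,\qquad|w(t)|^2\le C_0\big(4e^{-\lambda_1t}+8K_0^{-2}\big)M^2.
\]
Together with \eqref{rho}, this strictly improves \eqref{boot}. By continuity \eqref{boot} holds for all $t<T_*$. By \eqref{v-bound} and Proposition \ref{prop-local}(1), the solution exists on $[0,T]$ and $|v|_{\cY_T}\le M^2$. Finally,
\[
u(T)=(w+\rho+\zeta)(T)+\sqrt\eps\,z^>(T),
\]
where $|w(T)|\le M/4$, $|\rho(T)|\le c$, $|\zeta(T)|\le cM^{1/20}$ and $\sqrt\eps\,|z^>(T)|_\cX<1$. Hence $\Theta(u(T))\le M/2$.
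\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
Letting $M\to\infty$ in Theorem \ref{thm-apriori} gives global existence. It does so also with any additional force whose norm in $L^2(0,T;V')$ is bounded by a constant.

The process $u^x_{\eps,\delta}-\sqrt\eps\,z_\delta$ solves \eqref{sol} with $f=0$ and with $(z,\fz)$ replaced by $(z_\delta,z_\delta\otimes z_\delta-c_\delta1_D\mathrm{Id})$. The convergence therefore follows from Propositions \ref{prop-noise} and \ref{prop-local}(2). It shows that $u_\eps^x$ is a measurable function of the increments of $W$ after time $0$, although $z(0)$ appears in \eqref{sol}. By Proposition \ref{prop-local}(2), $x_k\to x$ implies $u_\eps^{x_k}\to u_\eps^x$ almost surely, which is the Feller property.

By uniqueness, $u_\eps^x(t+\cdot)$ is the solution started from $u_\eps^x(t)$ with the shifted noise. For a deterministic starting point this solution is independent of the past up to time $t$. Approximating $u_\eps^x(t)$ by simple random variables and using Proposition \ref{prop-local}(2) once more, we obtain the Markov property.
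\end{proof}

\section{Exponential estimates}\label{sec-exp}

Theorem \ref{thm-apriori} gives no rate of convergence, but it allows large adapted forces. This is enough to produce Gaussian tails. Let $\cP_s$ be the set of progressively measurable controls on $[0,T]$ whose action is almost surely at most $s$. Part (1) of the next lemma is a variant of the criterion in \cite{BFZ}.

\begin{lemma}\label{lem-var}
Let $\Gamma\subset C([0,T];\cX)$ be a Borel set.
\begin{enumerate}
\item If $\PP(u_\eps^{x,\vp}\in\Gamma)\le p$ for all $\vp\in\cP_s$, then $\PP(u_\eps^x\in\Gamma)\le e^{-(1-p)s/\eps}$.
\item If $\PP(u_\eps^{x,\vp}\in\Gamma)\ge q>0$ for some $\vp\in\cP_s$, then $\PP(u_\eps^x\in\Gamma)\ge e^{-(s/\eps+\log2)/q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_\eps^x=\Phi(W)$ and $W^\vp=W+\eps^{-1/2}\int_0^\cdot\vp\,dt$. For $\vp\in\cP_s$ we have $\Phi(W^\vp)=u_\eps^{x,\vp}$. Indeed, the regularized solutions driven by $W^\vp$ converge in probability to the left side by Girsanov's theorem, and to the right side by Proposition \ref{prop-local}(2).

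(1) For bounded measurable $F$, the variational formula of \cite{BD} states that
\[
-\eps\log\E\,e^{-F(W)/\eps}=\inf_\vp\,\E\Big[\frac12\int_0^T|\vp|^2dt+F(W^\vp)\Big],
\]
the infimum being over adapted controls. Take $F=s\,1_{\{\Phi\notin\Gamma\}}$. Given $\vp$, let $\vp'\in\cP_s$ be $\vp$ switched off when its action reaches $s$. On the event $\{u_\eps^{x,\vp'}\notin\Gamma\}$, either $\vp$ has action at least $s$, or $\vp=\vp'$ and $F(W^\vp)=s$. So the infimum is at least $(1-p)s$, while $\PP(u_\eps^x\in\Gamma)\le\E\,e^{-F(W)/\eps}$.

(2) The relative entropy of the law of $W^\vp$ with respect to that of $W$ is at most $s/\eps$. It is at least $-q\log\PP(u_\eps^x\in\Gamma)-\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-invariant}]
\emph{Tails.} Choose $\kappa>0$ so that $\vp\in\cP_{\kappa M^2}$ implies $|Q\vp|_{L^2(0,T_0;V')}\le M/K_0$. By Theorem \ref{thm-apriori} with $M=2r$ and Lemma \ref{lem-var}(1) with $p=1/2$, there is $r_0$ such that
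\begin{equation}\label{onestep}
\PP\big(\Theta(u_\eps^x(T_0))>r\big)\le e^{-2\kappa r^2/\eps},\qquad r\ge\max\big(r_0,\tfrac12\Theta(x)\big),\quad\eps\le\eps_0.
\end{equation}
If $\nu_\eps$ is invariant, it follows that $\nu_\eps(\Theta>r)\le\nu_\eps(\Theta>2r)+e^{-2\kappa r^2/\eps}$ for $r\ge r_0$. Iterating, and enlarging $r_0$, we get \eqref{tails}.

\emph{Existence.} Integrating \eqref{onestep} in $r$ gives
\begin{equation}\label{lyap}
\E\,\Theta(u_\eps^x(T_0))\le\tfrac12\Theta(x)+c.
\end{equation}
The embedding $H_{1/4}\hookrightarrow\cX$ is compact. Hence, by Theorem \ref{thm-apriori}, the measures $T_0^{-1}\int_0^{T_0}P_t^\eps(x,\cdot)\,dt$ with $\Theta(x)\le M$ form a tight family, for every $M$. With \eqref{lyap}, this shows that the averages of $P_t^\eps(0,\cdot)$ over $[0,nT_0]$ are tight. Their limit points are invariant by the Feller property.

\emph{Mixing.} Let $\alpha\le1/4$. By Harris' theorem, see \cite{HMS}, assertion (2) follows from \eqref{lyap} once we show that, for every $M$,
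\begin{equation}\label{small}
\sup\big\{P^\eps_{T_0}(x,\Gamma)-P^\eps_{T_0}(x',\Gamma):\ \Theta(x),\Theta(x')\le M,\ \Gamma\text{ Borel}\big\}<1.
\end{equation}
We use a coupling by change of measure, in the spirit of \cite{ATW}. Let $v,v'$ solve \eqref{sol} for $x,x'$, with $f=0$. By Theorem \ref{thm-apriori} there is $K=K(M,\eps)$ such that the event
\[
\Omega_0=\big\{|v|_{\cY_{T_0}}+|v'|_{\cY_{T_0}}+\sqrt\eps\,|z|_{\cZ_{T_0}}<K\big\}
\]
has probability at least $3/4$. Let $\sigma$ be the first time at which $|v'-v|_{1/4}\le K$. It is the hitting time of a compact subset of $\cX$, and $\sigma\le1$ on $\Omega_0$.

For $t_0\le1$, the function $a(t)=e^{-(t-\sigma)A}(v'-v)(\sigma)$ has norm at most $cKt_0^{1/8}$ in $L^4(\sigma,\sigma+t_0;E)$. We fix $t_0$ so small that Lemma \ref{lem-pert} applies to this datum. If $\sigma\le1$, let $\xi$ solve \eqref{pert} from time $\sigma$, with $\sqrt\eps\,z$ in place of $z$ and with $\chi(t)=1-(t-\sigma)/t_0$. We stop at time $\sigma+t_0$, or earlier if $|v|_{\cY_t}+\sqrt\eps|z|_{\cZ_t}$ has reached $K$. On this interval we put $\vp=-t_0^{-1}Q^{-1}\xi$, and elsewhere $\vp=0$. Since $\alpha\le1/4$, $\vp\in\cP_s$ for some $s=s(M,\eps)$.

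Multiplying the equation for $\xi$ by $\chi$, we see that $v+\chi\xi$ solves the equation for $v$ with the additional force $\chi'\xi=Q\vp$. It equals $v'$ at time $\sigma$ and $v$ at time $\sigma+t_0$. Thus $u_\eps^{x',\vp}(T_0)=u_\eps^x(T_0)$ on $\Omega_0$. If $P^\eps_{T_0}(x,\Gamma)\ge1/2$, Lemma \ref{lem-var}(2) with $q=1/4$ bounds $P^\eps_{T_0}(x',\Gamma)$ from below by a positive constant. This proves \eqref{small}.
\end{proof}

\section{Lower bounds}\label{sec-lower}

Let $\bar u_\eps(t)$, $t\in\R$, be the stationary solution with one-time law $\nu_\eps$.

\begin{theorem}\label{thm-lower}
Every sequence $\eps_k\to0$ has a subsequence along which $\nu_\eps$ satisfies an LDP in $\cX$, and in $H$ if $\alpha>0$. The level sets of the rate function $I$ are compact in $H$. Along this subsequence, for every open $O\subset C([0,T];\cX)$ that contains $u_0^{x,\vp}$,
\begin{equation}\label{lower}
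\liminf\eps\log\PP(\bar u_\eps\in O)\ge-I(x)-\frac12\int_0^T|\vp|^2dt.
\end{equation}
Moreover,
\begin{equation}\label{sub}
I(y)\le I(x)+\rU(x,y),\qquad x,y\in H.
\end{equation}
\end{theorem}

We first record the uniform LDP on bounded time intervals. Distances between paths are taken in $C([0,T];\cX)$, and $\Gamma_s^x$ denotes the set of paths $u_0^{x,\vp}$ with action at most $s$.

\begin{lemma}\label{lem-finite}
Let $T,R,r>0$ and $s\ge0$. As $\eps\to0$, uniformly in $|x|_\cX\le R$ and $u\in\Gamma_s^x$,
\[
\PP\big(\dist(u_\eps^x,u)<r\big)\ge e^{-(s+o(1))/\eps},\qquad\PP\big(\dist(u_\eps^x,\Gamma_s^x)\ge r\big)\le e^{-(s-o(1))/\eps}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop-local}(3) the skeleton paths in question are bounded in $\cY_T$. So Proposition \ref{prop-local}(2) shows that $\dist(u_\eps^{x,\vp},u_0^{x,\vp})\to0$ in probability, uniformly in $|x|_\cX\le R$ and $\vp\in\cP_s$. Now apply the two parts of Lemma \ref{lem-var}.
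\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Given $s$, use \eqref{tails} to choose $R$ with $\nu_\eps(|x|_\cX>R)\le e^{-s/\eps}$. By invariance and Lemma \ref{lem-finite}, for every $r>0$,
\begin{equation}\label{tight}
\limsup_{\eps\to0}\eps\log\nu_\eps\big(\dist_\cX(\cdot,K(R,s))\ge r\big)\le-s.
\end{equation}
Since $K(R,s)$ is relatively compact, $\{\nu_{\eps_k}\}$ is exponentially tight, and an exponentially tight sequence has a subsequence that satisfies an LDP; see \cite[Lemma 3.3 and Theorem 3.7]{FK}. By \eqref{tight}, $\{I<s\}$ lies in the closure of $K(R,s)$. So the level sets are compact in $H$.

If $\alpha>0$, then $z(1)\in H$, and $u_\eps^{x,\vp}(1)-u_0^{x,\vp}(1)\to0$ in $H$ with the uniformity stated in the proof of Lemma \ref{lem-finite}. Then \eqref{tight} holds for the distance of $H$, and so does the LDP.

By Lemma \ref{lem-skel}(1) there is $r>0$ such that $O$ contains the $r$-neighborhood of $u_0^{x',\vp}$ whenever $|x'-x|_\cX<r$. Integrating the first bound of Lemma \ref{lem-finite} over these $x'$ gives \eqref{lower}. Applied to neighborhoods of the endpoint, \eqref{lower} gives $I(u_0^{x,\vp}(T))\le I(x)+\frac12\int_0^T|\vp|^2dt$. Since $I$ is lower semicontinuous, \eqref{sub} follows.
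\end{proof}

\section{Upper bounds}\label{sec-upper}

We keep the subsequence and the function $I$ of Theorem \ref{thm-lower}.

\begin{theorem}\label{thm-upper}
For every closed $F\subset C([0,T];\cX)$,
\begin{equation}\label{upper}
\limsup\eps\log\PP(\bar u_\eps\in F)\le-\inf\Big\{I(x)+\frac12\int_0^T|\vp|^2dt:\ u_0^{x,\vp}\in F\Big\}.
\end{equation}
Moreover, \eqref{rate} holds with $J=I|_\cM$.
\end{theorem}

\begin{proof}
Let $s$ be smaller than the infimum and let $\eta>0$. Take $x$ with $I(x)\le s$. By Lemma \ref{lem-skel}(1) there is $r_x>0$ such that, for $|x'-x|_\cX\le r_x$, we have $\dist(\Gamma^{x'}_{s-I(x)},F)\ge r_x$ and $I(x')\ge I(x)-\eta$. By Lemma \ref{lem-finite},
\[
\PP\big(\bar u_\eps\in F,\ |\bar u_\eps(0)-x|_\cX\le r_x\big)\le e^{-(s-\eta-o(1))/\eps}.
\]
Finitely many of the corresponding open balls cover $\{I\le s\}$, and the complement of their union has measure at most $e^{-(s-o(1))/\eps}$. This proves \eqref{upper}.

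Now let $I(y)<\infty$. Apply \eqref{upper} to $F=\{u:|u(1)-y|_\cX\le r\}$ and let $r\to0$. By compactness we find $x$ and $\vp$ with $u_0^{x,\vp}(1)=y$ and $I(x)+\frac12\int_0^1|\vp|^2dt\le I(y)$. Repeating this, and using \eqref{sub} at non-integer times, we obtain a controlled path $u$ on $(-\infty,0]$ with $u(0)=y$ and
\[
I(u(t))+\frac12\int_t^0|\vp|^2ds\le I(y),\qquad t\le0.
\]
This path stays in a compact subset of $H$, and the action of $\vp$ on $(-\infty,t]$ tends to zero as $t\to-\infty$. So its limit points at $-\infty$ form a compact set that is forward invariant for the uncontrolled equation. That set contains some $x\in\cM$, and lower semicontinuity gives $I(x)+\rU(x,y)\le I(y)$. Together with \eqref{sub} this is \eqref{rate}.
\end{proof}

One more fact is needed. It is proved in the next section.

\begin{lemma}\label{lem-balance}
The restriction of $I$ to $\cM$ is balanced.
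\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part (1) follows from Theorems \ref{thm-lower} and \ref{thm-upper} and Lemma \ref{lem-balance}. For part (2) it is enough to show that two balanced functions $J_1,J_2$ coincide, because then all subsequential rate functions agree. As with the disconnectedness condition of weak KAM theory \cite{FFR}, we look at the range of $J_1-J_2$.

This range is countable. If it has more than one point, choose a number $\theta$ outside it and between two of its points. Then $\cM_-=\{J_1-J_2<\theta\}$ and $\cM_+=\{J_1-J_2>\theta\}$ form a partition of $\cM$ into non-empty closed sets. Let $\beta_i$ be the common value of the two sides of \eqref{balance} for $J_i$. The left sides show that $\beta_1<\beta_2+\theta$, and the right sides show that $\beta_1>\beta_2+\theta$. This is impossible. So $J_1-J_2$ is constant, and it is zero because both functions have minimum zero.
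\end{proof}

\section{Proof of Lemma \ref{lem-balance}}\label{sec-balance}

Since $\min I=0$, formula \eqref{rate} shows that $I$ vanishes somewhere on $\cM$. By \eqref{sub} and Lemma \ref{lem-U} it is finite on $\cM$. It remains to prove \eqref{balance}. Call its two sides $\beta_{-+}$ and $\beta_{+-}$. By symmetry it suffices to show that $\beta_{+-}\le\beta_{-+}$.

Let $O_\pm$ be the open $r$-neighborhoods of $\cM_\pm$ in $\cX$, with $r$ so small that their closures are disjoint. Put $\iota(t)=-1$ if $\bar u_\eps$ has visited $\overline{O}_-\cup\overline{O}_+$ by time $t$ and its latest visit was to $\overline{O}_-$. Put $\iota(t)=1$ otherwise. This process is stationary and takes two values, so for every $T$
\begin{equation}\label{flux}
\PP\big(\iota(0)=-1,\ \iota(T)=1\big)=\PP\big(\iota(0)=1,\ \iota(T)=-1\big).
\end{equation}
The left side is at least $\PP(\bar u_\eps(0)\in O_-,\ \bar u_\eps(T)\in O_+)$. Given $\eta>0$, the definition of $\rU$ and \eqref{lower} provide $T$ for which this is at least $e^{-(\beta_{-+}+\eta)/\eps}$ when $\eps$ is small.

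On the event on the right side of \eqref{flux}, for every $n$, the restriction of $\bar u_\eps$ to $[-n,T]$ belongs to one of the closed sets
\begin{align*}
F_1&=\{u:\ u(t)\notin O_-\cup O_+\text{ for all }t\in[-n,0]\},\\
F_2&=\{u:\ u(t)\in\overline{O}_+\text{ and }u(t')\in\overline{O}_-\text{ for some }t\le t'\}.
\end{align*}

For $F_1$, the infimum in \eqref{upper} tends to infinity with $n$. Otherwise, by \eqref{sub}, there would be arbitrarily long controlled paths of bounded action that stay in a fixed level set of $I$ and avoid $O_-\cup O_+$. They contain arbitrarily long pieces of arbitrarily small action. A limit of such pieces is an uncontrolled forward orbit whose closure is compact, forward invariant and disjoint from $\cM$. No such set exists.

For $F_2$, by \eqref{sub}, the infimum in \eqref{upper} is at least
\[
\beta(r)=\inf\{I(x)+\rU(x,y):\ x\in\overline{O}_+\cap H,\ y\in\overline{O}_-\cap H\}.
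\]
Taking $n$ large, we deduce from \eqref{flux} that $\beta(r)\le\beta_{-+}+\eta$. By \eqref{sub}, almost minimizing points $x,y$ lie in a fixed level set of $I$. Letting $r\to0$ and using compactness and lower semicontinuity, we get $\beta_{+-}\le\beta_{-+}+\eta$. \qed

\appendix

\section{The stochastic convolution and its square}\label{app-A}

Here we prove Proposition \ref{prop-noise}, apart from a statement on expectations that is left to Appendix \ref{app-B}. For $g:[\lambda_1,\infty)\to[-1,1]$ put $z^g=g(A)z$ and $\|g\|=\sup_\lambda\lambda^{-1/10}|g(\lambda)|$.

\begin{lemma}\label{lem-wick}
Let $g,g'$ have bounded support and let $p<\infty$. The norms in $L^p(\Omega)$ of
\[
|z^g(t)|_\cX,\qquad|z^g(t)|_\cC,\qquad\big|z^g(t)\otimes z^{g'}(t)-\E\big[z^g(t)\otimes z^{g'}(t)\big]\big|_{H^{-1/4}}
\]
are at most $c_p\|g\|$.
\end{lemma}

\begin{proof}
Let $s=\gamma+1/5=0.21$. The covariances of $z^g(t)$ and $z^{g'}(t)$ are bounded by $c\|g\|^2A^{s-1}$ and $cA^{\gamma-1}$. By \eqref{LT} and the bound on the rank of $\pi_j$,
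\[
\E|e^{-rA}\pi_jz^g(t)|_E^4\le c\|g\|^4\,2^{j(4s+1)}e^{-4^j\lambda_1r}.
\]
Hence $\E|\pi_jz^g(t)|_\cX^4\le c\|g\|^42^{j(4s-1)}$. As $s<1/4$, summing over $j$ gives the first bound.

By the dual of \eqref{extension}, the covariances $C,C'$ of the extensions by zero satisfy, on $L^2(\T;\R^2)$,
\[
C\le c\|g\|^2(1-\Delta)^{s-1},\qquad C'\le c(1-\Delta)^{\gamma-1}.
\]
So the $j$-th Littlewood-Paley block of $z^g(t)$ on $\T$ has variance at most $c\|g\|^24^{js}$ at every point. Since $s<2/9$, the second bound follows from the Besov embedding.

The $k$-th Fourier coefficient of an entry of $z^g\otimes z^{g'}$ is $\lb z^g,L_kz^{g'}\rb$, where $L_k$ is multiplication by a constant matrix times the $k$-th character. Its variance is at most $2\Tr(CL_kC'L_k^*)$, and this quantity is increasing in $C$ and in $C'$. With $\lb k\rb=1+|k|$, the variance is therefore at most
\[
c\|g\|^2\sum_l\lb l\rb^{2s-2}\lb k-l\rb^{2\gamma-2}\le c\|g\|^2\lb k\rb^{2s+2\gamma-2}.
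\]
Since $s+\gamma<1/4$, this is summable against $\lb k\rb^{-1/2}$. We get the third bound for $p=2$, and for all $p$ by hypercontractivity.
\end{proof}

By linearity in $g$ and $g'$, and by symmetry, the three objects and their bounds extend to $g,g'$ of unbounded support. The choice $g=1_{(\Lambda^2,\infty)}$ gives \eqref{high}. The increment $z^g(t)-z^g(t')$ has the law of $\sqrt2\,z^{\tilde g}(0)$, where $\tilde g^2=g^2(1-e^{-|t-t'|\lambda})$, and
$\|\tilde g\|\le|t-t'|^{1/20}\|g\|^{1/2}$. As $\|1-g_\delta\|\to0$, Kolmogorov's criterion gives the convergence of $z_\delta$ stated in Proposition \ref{prop-noise}. The lemma also shows that $z_\delta\otimes z_\delta-\E[z_\delta\otimes z_\delta]$ converges in $L^4(\Omega\times[0,T];H^{-1/4})$. The proof of Proposition \ref{prop-noise} is completed by Proposition \ref{prop-stress} below.

\section{Behavior of the mean stress near the wall}\label{app-B}

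\begin{proposition}\label{prop-stress}
There are constants $c_\delta$ such that $\E[z_\delta(t)\otimes z_\delta(t)]-c_\delta\mathrm{Id}$ converges in $L^2(D)$ as $\delta\to0$. If $\alpha>0$ one can take $c_\delta=0$.
\end{proposition}

For a trace class operator $C$ on $L^2(D;\R^2)$, let $\varrho[C]$ be its matrix density, defined by $\Tr(CF)=\int_D\operatorname{tr}(\varrho[C]F)$ for bounded matrix fields $F$. Operators on $H$ are extended by zero on $H^\perp$. If $C$ is the covariance of $\zeta$, then $\varrho[C]=\E[\zeta\otimes\zeta]$.

\begin{lemma}\label{lem-resolvent}
There are matrix fields $r_a$, $a>0$, with $|r_a|_{L^2(D)}\le c\,a^{-1/5}$, and numbers $c(a,b)$, such that
\[
\varrho\big[(A+a)^{-1}-(A+b)^{-1}\big]=c(a,b)\,\mathrm{Id}-r_a+r_b,\qquad0<a<b.
\]
\end{lemma}

\begin{proof}
Consider the divergence free fields in $H^1(\R^2)$, with the norm $\|g\|_a^2=\int(a|g|^2+|\nabla g|^2)$. They contain $V$ as a closed subspace. Let $\{g_i\}$ be an orthonormal basis of its orthogonal complement $V^\perp$. Let $\mathcal G_a$ be the Stokes resolvent in the whole plane. For $f\in L^2(D;\R^2)$, $\mathcal G_af$ represents the functional $\lb f,\cdot\rb$, and its orthogonal projection on $V$ is $(A+a)^{-1}f$. Hence, in $D$,
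\[
(A+a)^{-1}f=\mathcal G_af-\sum_i\lb f,g_i\rb g_i.
\]
The operator $\mathcal G_a-\mathcal G_b$ is non-negative and has a continuous convolution kernel. By rotation invariance its value at the origin is $c(a,b)\mathrm{Id}$. So it remains to estimate $r_a=\sum_ig_i\otimes g_i$.

Let $g\in V^\perp$. In $D$ we have $(a-\Delta)\operatorname{curl}g=0$, and therefore $(a-\Delta)\Delta g=0$. Fix $\xi\in D$ and $d=\dist(\xi,\partial D)$. The mean $F(r)$ of $g$ over the circle of radius $r<d$ around $\xi$ is a smooth radial solution of the same equation. Thus $F(r)=g(\xi)+\psi(r)e$, for some vector $e$, where $\psi(r)=I_0(\sqrt a\,r)-1$ and $I_0$ is the modified Bessel function. Its power series shows that $\psi(2r)\ge4\psi(r)>0$. Eliminating $e$ we get
\[
3|g(\xi)|\le4|F(r)|+|F(2r)|.
\]
We average over $d/4<r<d/2$ and use the H\"older and Gagliardo-Nirenberg inequalities:
\[
|g(\xi)|\le c\,d^{-1/5}|g|_{L^{10}}\le c\,d^{-1/5}a^{-1/10}\|g\|_a.
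\]
By Bessel's inequality, $\sum_i|g_i(\xi)|^2\le c\,a^{-1/5}d^{-2/5}$. Since $D$ is Lipschitz, $d^{-2/5}\in L^2(D)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stress}]
If a Gaussian field $\zeta$ has covariance at most $cA^{-1-\theta}$ with $\theta>0$, then \eqref{LT} gives $\E|\pi_j\zeta|_{L^4}\le c\,2^{-j\theta}$. So $\zeta\in L^4(\Omega;L^4)$ and $\E[\zeta\otimes\zeta]\in L^2(D)$. For $\alpha>0$ this argument shows that $z_\delta(t)\to z(t)$ in $L^4(\Omega;L^4)$, and we are done.

Let $\alpha\le0$. Twice the covariance of $z_\delta(t)$ equals
\[
\big[A^{-1-\alpha}-(A+1)^{-1-\alpha}\big]+\big[(A+1)^{-1-\alpha}-(A+\delta^{-1})^{-1-\alpha}\big].
\]
The first bracket does not depend on $\delta$ and has a density in $L^2(D)$, by what we have just said. For the second we write $\lambda^{-1-\alpha}=\int(\lambda+a)^{-1}\mu(da)$, where $\mu$ is the unit mass at $0$ if $\alpha=0$, and a multiple of $a^{-1-\alpha}da$ on $(0,\infty)$ if $\alpha<0$. By Lemma \ref{lem-resolvent}, the density of the second bracket is a constant multiple of the identity plus
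\[
-\int r_{1+a}\,\mu(da)+\int r_{\delta^{-1}+a}\,\mu(da).
\]
Since $\alpha>-1/5$, both integrals converge in $L^2(D)$, and the norm of the second is at most $c\,\delta^{\alpha+1/5}$.
\end{proof}

\end{document}
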